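\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Sectional Curvature Pinching of Negatively Curved Manifold Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pinching problem for fundamental groups of closed negatively curved manifolds, allowing the comparison manifold to be noncompact and of any dimension. For every $\epsilon>0$ and $n\geq 9$, we construct a closed $n$-manifold with $-4-\epsilon\leq K\leq -1$ whose fundamental group is not linear over any field, and is not the fundamental group of any complete manifold with $-4\leq K\leq -1$. This comes from showing that quarter pinching is the exact threshold for the superrigidity of quaternionic hyperbolic lattices: under any weaker pinching, one can kill a closed geodesic in a finite cover. The proof uses a family of quarter-pinched extensions of 2-step nilmanifolds. In the other direction, for every $a\geq 1$ and $n\geq 15$, we construct a closed negatively curved $n$-manifold whose fundamental group is not that of any complete manifold, of any dimension, with $-a^2\leq K\leq -1$.
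\end{abstract}

\maketitle

\subsubsection*{Keywords}
Pinching; Negative Curvature; Superrigidity; Nilpotent Lie Groups; Hyperbolization

\subsubsection*{Mathematics Subject Classification} 53C20, 53C24, 20F67, 22E40

\section{Introduction}

The pinching problem asks what the ratio $\frac{K_{\min}}{K_{\max}}$ of the extreme sectional curvatures says about topology. In positive curvature, the rank one symmetric spaces mark a threshold \cite{BS}, and no new simply connected manifolds appear slightly beyond it \cite{PT}. In negative curvature, Gromov and Thurston \cite{GT} found, in each dimension $n\geq 4$, closed manifolds that are negatively curved but only with arbitrarily bad pinching. Their obstruction works in a fixed dimension. Since negatively curved manifolds are aspherical, it is natural to look for obstructions that depend on the fundamental group alone.

One such obstruction comes from nilpotent groups. Eberlein and Heber \cite{EH} showed that a homogeneous manifold with $-4\leq K\leq -1$ is an extension $\R\ltimes N$ with $N$ at most 2-step nilpotent, and that every 2-step $N$ occurs. This motivated Tatsuno's study \cite{Tat} of the pinching of 2-step nilmanifolds. Belegradek and Kapovitch \cite{BK} proved that a complete manifold with $-a^2\leq K\leq -1$ and $k$-step nilpotent fundamental group has $a\geq k$. However, nilpotent subgroups of the fundamental group of a closed negatively curved manifold are cyclic.

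Another obstruction comes from harmonic maps. A cocompact quaternionic hyperbolic lattice is superrigid for actions on Hadamard manifolds with $-4\leq K\leq -1$: an action either fixes a point, possibly at infinity, or preserves a totally geodesic copy of the symmetric space \cite{Cor,Her,JY,MSY}. The Bochner formula behind this gives nothing for weaker pinching.

\begin{question}\label{question}
Is the fundamental group of every closed negatively curved manifold also the fundamental group of a complete manifold, of some dimension, with $-4\leq K\leq -1$? Is this true if $4$ is replaced by a larger universal constant? Is every such group linear?
\end{question}

We answer all three parts in the negative.

\begin{maintheorem}\label{thm_nonlinear}
For every $\epsilon>0$ and $n\geq 9$, there is a closed Riemannian $n$-manifold $M$ with $-4-\epsilon\leq K\leq -1$ such that the following hold.
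\begin{enumerate}
\item $\pi_1(M)$ has no faithful finite-dimensional representation over any field.
\item $\pi_1(M)$ is not the fundamental group of a complete manifold, of any dimension, with $-4\leq K\leq -1$.
\item $M$ is not homotopy equivalent to a closed manifold with nonpositive curvature operator.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Almost quarter-pinched closed manifolds with no quarter-pinched metric were constructed by Farrell and Jones \cite{FJ} and Minemyer \cite{Min}. Aravinda and Farrell \cite{AF} gave negatively curved manifolds with no metric of nonpositive curvature operator; these are homeomorphic to locally symmetric spaces. Nonlinear word hyperbolic groups were found by M.~Kapovich \cite{Kap} and by Canary, Stover and Tsouvkas \cite{CST}. We know of no earlier closed Riemannian manifold of negative curvature whose fundamental group was shown to be nonlinear. Strict hyperbolization alone gives linear groups \cite{LR}.
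\end{remark}

The second result is a form of the Gromov--Thurston theorem that is uniform in the dimension of the comparison manifold.

\begin{maintheorem}\label{thm_unbounded}
For every $a\geq 1$ and $n\geq 15$, there is a closed Riemannian $n$-manifold with $K<0$ whose fundamental group does not act properly by isometries on any Hadamard manifold, of any dimension, with $-a^2\leq K\leq -1$.
\end{maintheorem}

In both cases we first build an open manifold of the following kind.

\begin{definition}
A Riemannian manifold $(W,g)$ is \emph{asymptotically hyperbolic} if it is the interior of a compact manifold $\overline W$ with nonempty boundary, and $g=x^{-2}\bar g$, where $\bar g$ is a smooth metric on $\overline W$ and $x$ is a boundary defining function with $|dx|_{\bar g}=1$ on $\partial\overline W$.
\end{definition}

Such a manifold is complete. We call a nontrivial group element \emph{primitive} if it is not a proper power, and we write $\ncl{\gamma}$ for the normal closure of $\gamma$.

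\begin{maintheorem}\label{thm_kill}
Let $\bX$ be a complex, quaternionic or Cayley hyperbolic space of nonconstant curvature and real dimension $d$. Let $\Gamma_0$ be a torsion-free cocompact lattice of orientation preserving isometries, and let $\gamma\in\Gamma_0$ be primitive. Let $\epsilon>0$ and $n>d$.

Then, there is a finite index subgroup $\Gamma\subseteq\Gamma_0$ containing $\gamma$ such that $\Gamma/\ncl{\gamma}$ is infinite and is the fundamental group of an asymptotically hyperbolic $n$-manifold with $-4-\epsilon\leq K\leq -1+\epsilon$.
\end{maintheorem}

\begin{remark}
In the quaternionic case, $\Gamma/\ncl{\gamma}$ has Kazhdan's property (T) and acts properly on no Hadamard manifold with $-4\leq K\leq -1$ (Proposition \ref{prop_rigid}). Thus the constant $4$ in superrigidity is optimal in a strong sense. Just beyond it, a nonelementary action of a lattice can have an infinite kernel.
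\end{remark}

The idea is as follows. Far from a closed geodesic, the boundary of a tube looks like a 2-step nilmanifold of Heisenberg type. Its bracket can be scaled down to zero while the solvable extension stays quarter-pinched. We carry out this scaling slowly while moving into the tube. For this, the center has to contract slightly faster than in $\bX$, which accounts for the $\epsilon$. Once the bracket is negligible, the tube can be replaced by a cone, and one extra dimension gives enough room to smooth the cone point.

To pass to closed manifolds we use the following.

\begin{maintheorem}\label{thm_close}
Let $W$ be a connected asymptotically hyperbolic $n$-manifold with $K<0$, and let $0<\epsilon<1$. Then, there are a compact domain $W_0\subseteq W$ with convex boundary, onto which $W$ deformation retracts, and a closed Riemannian $n$-manifold $\widehat W$ containing $W_0$, with $|K+1|\leq\epsilon$ outside $W_0$. In particular, $\pi_1(W)$ embeds in $\pi_1(\widehat W)$.
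\end{maintheorem}

Theorem \ref{thm_close} is a relative version of Ontaneda's Riemannian hyperbolization \cite{Ont}, close to his treatment of cusps. The underlying space is that of Charney and Davis \cite{CD} (see \cite{Bel} for the relative case), and the plan of smoothing it one stratum at a time, using pieces with wide collars, is Ontaneda's. We include a proof of the form that we need. It is short because we smooth Euclidean cones, where scaling is available, and only afterwards pass to hyperbolic ones.

\subsubsection*{Organization.} Section \ref{sec_prelim} collects preliminaries. Section \ref{sec_tubes} treats 2-step nilmanifolds and tubes, and Theorem \ref{thm_kill} is proved in Section \ref{sec_kill}. Theorems \ref{thm_close} and \ref{thm_nonlinear} are proved in Section \ref{sec_close}, and Theorem \ref{thm_unbounded} in Section \ref{sec_large}.

\section{Preliminaries}\label{sec_prelim}

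We write $H^k$ for real hyperbolic space of curvature $-1$, and $\Rm(V,V')=\langle R(V,V')V',V\rangle$.

\subsection{Curvature Formulas}
Consider a metric $dr^2+g_r$ on $I\times L$. Let $A=\partial_r$, let $S=\frac12g_r^{-1}\partial_rg_r$ be the shape operator, and let $\nabla$ be the connection of $g_r$. For $U,U'$ tangent to $L$, the Gauss, Codazzi and Riccati equations give
\begin{equation}\label{eq_GCR}
\begin{split}
\Rm(aA+U,U')={}&\Rm_{g_r}(U,U')-\langle SU\wedge SU',U\wedge U'\rangle-a^2\langle(\partial_rS+S^2)U',U'\rangle\\
&-2a\langle(\nabla_US)U'-(\nabla_{U'}S)U,U'\rangle .
\end{split}
\end{equation}
Every 2-plane has an orthonormal basis of the form $aA+U,\,U'$. In particular, if $(L,h)$ is closed, then $dr^2+\sinh^2r\,h$ has curvature $-1+O(e^{-2r})$ as $r\to\infty$.

\begin{lemma}[\cite{BO}]\label{lem_warp}
Each sectional curvature of a warped product $g_E+w^2g_P$, where $w$ is a positive function on $E$, is a convex combination of sectional curvatures of $E$, values of $-\Hess w/w$ on unit vectors, and numbers $(K_P-|\nabla w|^2)/w^2$.
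\end{lemma}

Suppose two metrics differ by $o(1)$ in $C^2$ on the slab $R\leq r\leq R+1$ as $R\to\infty$, the norm being taken in orthonormal frames with $C^1$-bounded structure functions. Then a cutoff function of $r$ passes from one metric to the other and changes the curvature by $o(1)$. We call this \emph{patching}.

\subsection{Slow Families}
Slow deformations of cone metrics go back to \cite{GT}. A smooth family $h_t$ of metrics on a closed manifold $L$ is \emph{$\delta$-slow} if $\partial_th_t$ and $\partial_t^2h_t$ have operator norm at most $\delta$ with respect to $h_t$.

\begin{lemma}\label{lem_extend}
Let $h_t$, $t\geq t_0$, be $\delta$-slow, and let $h$ be any metric on $L$. There is a $2\delta$-slow family, defined for all $t\in\R$, that equals $h_t$ for $t\geq t_0+2$ and equals $h$ for $t\ll0$.
\end{lemma}
\begin{proof}
Take $\tau$ with $\tau(t)=t$ for $t\geq t_0+2$, $\tau(t)=t_0+1$ for $t\leq t_0$, $0\leq\tau'\leq1$ and $|\tau''|\leq 1$. Then $h_{\tau(t)}$ is $2\delta$-slow and constant for $t\leq t_0$. Interpolate linearly between $h$ and $h_{t_0+1}$ with a cutoff function stretched over a long interval.
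\end{proof}

\begin{lemma}\label{lem_slow}
Let $h_t$ be $\delta$-slow on a compact interval, $0<\delta\leq 1$. Put $g=dr^2+\sinh^2r\,h_t$, where $\sinh r=\Lambda e^t$, and $w=\cosh r$. For all large $\Lambda$, we have $|K+1|\leq2\delta$ and $|\Hess w/w-g|\leq\delta$.
\end{lemma}
\begin{proof}
We have $dt/dr=\coth r$ and $S=\coth r\,(I+B)$, where $B=\frac12h_t^{-1}\partial_th_t$ has norm at most $\delta/2$. Thus $\Hess w/w-g$ is the bilinear form of $B$. As $\Lambda\to\infty$, the first and last terms of \eqref{eq_GCR} tend to $0$ uniformly on orthonormal pairs, while $S\to I+B$ and $\partial_rS+S^2\to I+2B-B^2+\frac12h_t^{-1}\partial_t^2h_t$. Hence $|K+1|\leq\frac74\delta+o(1)$.
\end{proof}

\subsection{Superrigidity}
Let $\bX$ be a quaternionic hyperbolic space of real dimension at least $8$, and let $\Gamma$ be a torsion-free cocompact lattice of isometries. We use the following known results.
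\begin{enumerate}
\item[(S1)] $\Gamma$ has property (T). Its amenable quotients are finite, and its isometric actions on real Hilbert spaces and complete $\R$-trees have fixed points (see \cite{BHV}).
\item[(S2)] A finite-dimensional representation of $\Gamma$ over any field is faithful or has finite image. This follows from \cite{Cor,GS}; see \cite[Section 8]{Kap}.
\item[(S3)] Let $\Gamma$ act isometrically on a Hadamard manifold $Y$ of nonpositive complex sectional curvature. Every equivariant harmonic map $\bX\to Y$ is totally geodesic \cite{Cor,JY,MSY}, and hence is constant or injective. The hypothesis on $Y$ holds if its curvature operator is nonpositive, or if $-4\leq K\leq-1$ \cite{Her,YZ}.
\end{enumerate}

\begin{proposition}\label{prop_rigid}
Let $\Pi$ be an infinite quotient of $\Gamma$ by a nontrivial normal subgroup. Then $\Pi$ is not linear, it does not act properly by isometries on a Hadamard manifold with $-4\leq K\leq-1$, and it does not embed in the fundamental group of a closed manifold with nonpositive curvature operator.
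\end{proposition}
\begin{proof}
The first claim is (S2). If one of the others fails, then $\Pi$ acts properly on a manifold $Y$ as in (S3). An equivariant map $\bX\to Y$ is not constant, since $\Pi$ is infinite. It is not injective, since the kernel acts freely on $\bX$. So it suffices to find an equivariant harmonic map.

For a closed target this is the Eells--Sampson theorem \cite{ES}. If $-4\leq K\leq-1$, the map exists unless $\Pi$ fixes a point at infinity \cite{Lab}. In that case the Busemann homomorphism $\Pi\to\R$ vanishes by (S1), so the displacements of the generators tend to $0$ along a ray. By the Margulis lemma $\Pi$ is virtually nilpotent, which contradicts (S1).
\end{proof}

\section{Two-Step Nilmanifolds and Tubes}\label{sec_tubes}

\subsection{Scaling the Bracket}
Let $\cV,\cZ$ be inner product spaces and let $\mu:\Lambda^2\cV\to\cZ$ be linear. It is a Lie bracket on $\cV\oplus\cZ$, with simply connected group $N_\mu$. The $j$-map is defined by $\langle j(Z)X,X'\rangle=\langle Z,\mu(X,X')\rangle$. For $X,X'\in\cV$ and $Z,Z'\in\cZ$, the left-invariant metric has $\nabla_XX'=\frac12\mu(X,X')$, $\nabla_XZ=\nabla_ZX=-\frac12j(Z)X$, $\nabla_ZZ'=0$, and (see \cite[(3.6)]{EH}, \cite[Section 2]{Tat})
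\begin{equation}\label{eq_nil}
\Rm(X+Z,X'+Z')=\tfrac14|j(Z)X'+j(Z')X|^2-\tfrac34|\mu(X,X')|^2-\langle j(Z)X,j(Z')X'\rangle .
\end{equation}
Let $N_\mu^+$ be the homogeneous space $\R\times N_\mu$ with the metric $dr^2+e^{2r}|\cdot|^2_{\cV}+e^{4r}|\cdot|^2_{\cZ}$. By \cite[Proposition 3.10]{EH}, it is quarter-pinched after a suitable rescaling of $\mu$. We need a whole segment of brackets.

\begin{proposition}\label{prop_bracket}
Suppose that $|j(Z)X|=2|Z||X|$ for all $Z,X$, and that $-4\leq K\leq-1$ on $N_\mu^+$. Then $-4\leq K\leq-1$ on $N_{c\mu}^+$ for all $c\in[0,1]$.
\end{proposition}
\begin{proof}
Let $U=X+Z$ and $U'=X'+Z'$ be arbitrary, and $\omega=(aA+U)\wedge U'$. Then $|\omega|^2=P_1+\dots+P_5$, where
\[
P_1=a^2|X'|^2,\quad P_2=|X\wedge X'|^2,\quad P_3=|X\otimes Z'-X'\otimes Z|^2,\quad P_4=a^2|Z'|^2,\quad P_5=|Z\wedge Z'|^2 .
\]
Write $j(Z)=2J_Z$, $\mu(X,X')=2\beta$ and $m=\langle J_ZX,J_{Z'}X'\rangle-\langle Z,Z'\rangle\langle X,X'\rangle$. Polarizing $|J_ZX|^2=|Z|^2|X|^2$ gives $\langle J_ZX',J_{Z'}X\rangle=\langle Z,Z'\rangle\langle X,X'\rangle-m$. So for the bracket $c\mu$, the expression \eqref{eq_nil} equals $c^2(P_3-6m-3|\beta|^2)$.

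The shape operator is $1$ on $\cV$ and $2$ on $\cZ$, and $(\nabla_US)U'-(\nabla_{U'}S)U=c(J_ZX'-J_{Z'}X-2\beta)$. Hence the other three terms of \eqref{eq_GCR} are $-(P_2+2P_3+4P_5)$, $-(P_1+4P_4)$ and $6ca\langle Z',\beta\rangle$. Altogether,
\[
-\Rm(aA+U,U')=|\omega|^2+3F_c,\qquad F_c=|aZ'-c\beta|^2+P_5+2c^2m+\tfrac13(1-c^2)P_3 .
\]
We know that $0\leq F_1\leq|\omega|^2$ for all choices of $a,U,U'$, and we must prove the same for $F_c$.

Let $P=|aZ'-c\beta|^2+P_5$. Replacing $X$ by $cX$ in $F_1\geq0$ gives $P+2cm\geq0$. Therefore $F_c\geq c(P+2cm)+(1-c)P\geq0$.

For the upper bound, we may change the sign of $a$ and assume $b:=-a\langle Z',\beta\rangle\geq0$. Since $2c(1-c)\leq1-c^2$,
\[
F_c\leq c^2F_1+(1-c^2)\left(P_4+P_5+\tfrac13P_3+b\right).
\]
Let $X^\perp$ be the component of $X$ orthogonal to $X'$. Then $b=|a\langle J_{Z'}X^\perp,X'\rangle|$ and $P_3\geq|X^\perp|^2|Z'|^2$. Thus $b\leq\sqrt{P_1P_3}\leq\frac12(P_1+P_3)$, and $F_c\leq|\omega|^2$ follows.
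\end{proof}

\subsection{Replacing a Tube by a Cone}
Let $\bX$ and $\gamma$ be as in Theorem \ref{thm_kill}, with $-4\leq K\leq-1$ on $\bX$. Let $Q$ be the unit normal bundle of the closed geodesic in $\bX/\langle\gamma\rangle$. By orientability, $Q\cong S^1\times S^{d-2}$. The complement of the geodesic is $(0,\infty)\times Q$, with a metric $g_{\bX}=dr^2+g_r$.

\begin{proposition}\label{prop_tube}
There is a metric $h$ on $Q$ with the following property. For every $\epsilon>0$ and all sufficiently large $r_1$, there are $r_2>r_1$ and a metric $g^*$ on $(0,\infty)\times Q$ such that
\begin{enumerate}
\item $g^*=dr^2+\sinh^2r\,h$ for $r\leq r_1$, and $g^*=g_{\bX}$ for $r\geq r_2$;
\item $-4-\epsilon\leq K\leq-1+\epsilon$ for $r\geq r_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $v\in Q$, write $v^\perp=E_1\oplus E_2$, where $E_i$ is the eigenspace of $R(\cdot,v)v$ with eigenvalue $-i^2$. A tangent vector to $Q$ at $v$ is a pair $(p,\eta)$, with $p$ tangent to the closed geodesic and $\eta$ orthogonal to it and to $v$. In a parallel frame, its Jacobi field is $\sum_{i=1,2}(\cosh(ir)\,p_i+i^{-1}\sinh(ir)\,\eta_i)$. Put $\theta_i=\frac12(p_i+\eta_i/i)$ and $h_i=|\theta_i|^2$. Then
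\begin{equation}\label{eq_tube}
g_r=e^{2r}h_1+e^{4r}h_2+b_r,
\end{equation}
where the tensors $b_r$ on $Q$ are bounded together with all derivatives. If $\theta_1=\theta_2=0$, then $0=\langle\eta,p\rangle=-|p_1|^2-2|p_2|^2$, so $p=\eta=0$. Hence $(\theta_1,\theta_2):T_vQ\to E_1\oplus E_2$ is an isomorphism. So $TQ=\cV\oplus\cZ$, where $\cV=\ker\theta_2$ and $\cZ=\ker\theta_1$ carry the metrics $h_1$ and $h_2$. Let $\mu_v:\Lambda^2\cV_v\to\cZ_v$ be the $\cZ$-component of the Lie bracket of sections of $\cV$.

Consider the metrics
\[
g_\psi=dr^2+e^{2r}h_1+e^{2\psi(r)}h_2,\qquad r\leq\psi\leq2r,\quad1\leq\psi'\leq3,
\]
and put $c=e^{\psi-2r}\leq1$. Cover $Q$ by finitely many orthonormal frames $X_i$ of $\cV$ and $Z_\alpha$ of $\cZ$. On a level of $r$, the fields $e^{-r}X_i$, $e^{-\psi}Z_\alpha$ are orthonormal. Their structure functions at $v$ are those of $c\mu_v$ up to $O(e^{-r})$, and the derivatives of these functions along the fields are $O(e^{-r})$. So the connection and curvature of the level agree with those of $N_{c\mu_v}$ up to $O(e^{-r})$. The shape operator is $1$ on $\cV$ and $\psi'$ on $\cZ$. By \eqref{eq_GCR}, with constants independent of $\psi$:
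\begin{enumerate}
\item[(a)] the sectional curvature of $g_\psi$ lies in $[-(\psi')^2,-1]$ up to $O(c+|\psi''|+e^{-r})$;
\item[(b)] the curvature tensor of $g_\psi$ is that of $N^+_{c\mu_v}$ up to $O(|\psi'-2|+|\psi''|+e^{-r})$.
\end{enumerate}

For $\psi=2r$, \eqref{eq_tube} shows that $g_{\bX}-g_\psi\to0$ in $C^2$ as $r\to\infty$. By (b), $N^+_{\mu_v}$ has the curvature tensor of $\bX$, with $\cV_v$ and $\cZ_v$ corresponding to $E_1$ and $E_2$. A plane spanned by a vector of $E_1$ and a vector of $E_2$ has curvature $-1$, since $\R v\oplus E_2$ is the complex, quaternionic or Cayley line through the second vector. By \eqref{eq_GCR} and \eqref{eq_nil}, this says $\frac14|j(Z)X|^2-2=-1$ for unit vectors. So Proposition \ref{prop_bracket} applies to every $\mu_v$.

Fix a small $\delta>0$, and choose $\psi$ with $|\psi''|\leq\delta$ as follows. Let $\psi=r$ for $r\leq r_1+1$. Let $\psi'$ increase to $2+\delta$ over an interval of length $3/\delta$. Up to this point $c\leq e^{3-r_1}$ on $r\geq r_1$, so (a) gives the required curvature bounds if $\delta$ is small and $r_1$ is large. Next keep $\psi'=2+\delta$ for a time $T$, decrease it to $2$ over an interval of length $2$, and keep it equal to $2$ afterwards. Here $\psi-2r$ is nondecreasing, and we choose $T$ so that its final value is $0$. On this part, (b) and Proposition \ref{prop_bracket} give the required bounds.

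Finally, let $h=4(h_1+h_2)$. Patch $g_\psi$ to $dr^2+\sinh^2r\,h$ on $[r_1,r_1+1]$, and to $g_{\bX}$ on a slab far out.
\end{proof}

\section{Killing a Closed Geodesic}\label{sec_kill}

\begin{lemma}\label{lem_wide}
For every $R$, there is a finite index subgroup $\Gamma\subseteq\Gamma_0$ containing $\gamma$ such that the tube $\{r\leq R\}\subseteq\bX/\langle\gamma\rangle$ embeds in $\bX/\Gamma$.
\end{lemma}
\begin{proof}
The elements outside $\langle\gamma\rangle$ that move the axis of $\gamma$ to within distance $2R$ of itself form finitely many double cosets $\langle\gamma\rangle g_i\langle\gamma\rangle$. The centralizer of $\gamma$ is $\langle\gamma\rangle$, so $[g_i,\gamma]\neq1$. Since $\Gamma_0$ is residually finite, these commutators survive in some finite quotient. Let $\Gamma$ be the preimage of the image of $\langle\gamma\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_kill}]
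We may assume $\epsilon<1$. Let $k=n-d$, let $s$ be the distance to a base point in $H^k$, and let $h$ be as in Proposition \ref{prop_tube}.

\emph{Step 1. Thickening the cone.} On $H^k\times(0,\infty)\times Q$ consider
\begin{equation}\label{eq_thick}
g_{H^k}+\cosh^2s\,(dr^2+\sinh^2r\,h).
\end{equation}
The metric $ds^2+\cosh^2s\,dr^2$ is hyperbolic. Its polar coordinates $(\tau,\phi)$ are given by
\[
\cosh\tau=\cosh s\cosh r,\qquad\sinh\tau\cos\phi=\cosh s\sinh r,\qquad\sinh\tau\sin\phi=\sinh s .
\]
In these coordinates, \eqref{eq_thick} is $d\tau^2+\sinh^2\tau\,h'$, where $h'=d\phi^2+\sin^2\phi\,g_{S^{k-1}}+\cos^2\phi\,h$ is a smooth metric on $D\times Q$ and $D=\{\phi<\pi/2\}$ is an open $k$-dimensional hemisphere. Note that $\tanh r=\tanh\tau\cos\phi$. So $\tau\geq r$, and $r\geq1$ implies $\phi<\pi/4$.

Since $Q\cong S^1\times S^{d-2}$ is a two-sided hypersurface in $\R^d$, we can embed $D\times Q$ as an open subset of $S^{n-1}$. Let $h''$ be a metric on $S^{n-1}$ that equals $h'$ on $\{\phi\leq\pi/4\}$. By Lemmas \ref{lem_extend} and \ref{lem_slow}, there is a metric $g''$ on $\R^n$ with $|K+1|\leq\epsilon$ that is hyperbolic near $0$ and equals $d\tau^2+\sinh^2\tau\,h''$ for $\tau\geq\tau_0$. Here $\tau$ is the radial coordinate.

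\emph{Step 2. Gluing.} Choose $r_1>\tau_0+2$ large enough for Proposition \ref{prop_tube}, and then choose $\Gamma$ by Lemma \ref{lem_wide} with $R=r_2+1$. Let $M^*$ be $\bX/\Gamma$ with the tube $\{r\leq r_1-1\}$ removed. The metric $g^*$ extends to $M^*$ by the locally symmetric metric. Set
\[
W_1=(H^k\times M^*,\ g_{H^k}+\cosh^2s\,g^*),\qquad
W_2=\bigl(\R^n\setminus\{\phi\leq\tfrac\pi4,\ \tanh\tau\cos\phi\geq\tanh r_1\},\ g''\bigr).
\]
By Step 1, the subsets $\{r_1-1<r<r_1\}$ of $W_1$ and $W_2$ are isometric. Let $W$ be obtained by identifying them. On $W_1\setminus W_2$ we have $-4-\epsilon\leq K\leq-1+\epsilon$ by Lemma \ref{lem_warp}, because $(K_{g^*}-\sinh^2s)/\cosh^2s$ is a convex combination of $K_{g^*}$ and $-1$. So these bounds hold on $W$.

Add the boundaries $s=\infty$ and $\tau=\infty$ to $W_1$ and $W_2$, with defining functions $e^{-s}$ and $e^{-\tau}$. On the overlap, the change of coordinates $(e^{-s},r)\mapsto(e^{-\tau},\phi)$ is a diffeomorphism up to the boundary. This gives a compact manifold $\overline W$, and the formulas for the two metrics show that $W$ is asymptotically hyperbolic.

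\emph{Step 3. The fundamental group.} The set $W_2$ is star-shaped, and $(W_1,W_1\cap W_2)$ is homotopy equivalent to $(\overline{M^*},Q)$. By van Kampen's theorem, $\pi_1(W)=\Gamma/\ncl{\gamma}$. By excision, $H_d(W)\cong H_d(\overline{M^*},Q)\cong\mathbb Z$. Since $W$ is complete with $K<0$, it is aspherical. So $\pi_1(W)$ is nontrivial and torsion-free, and hence infinite.
\end{proof}

\section{Closed Manifolds}\label{sec_close}

\subsection{Two Manifolds with Corners}
Let $W$ be as in Theorem \ref{thm_close}. The manifold $\widehat W$ will be made of products of a face of $\overline W$ with a face of a hyperbolic manifold with corners.

Take a smooth triangulation of $\partial\overline W$ with $m$ vertices. Let $C_1,\dots,C_m$ be the cells dual to the vertices. For $J\subseteq\{1,\dots,m\}$, put $C_J=\bigcap_{j\in J}C_j$, with $C_\emptyset=\overline W$. We use the standard fact that $\overline W$ can be made a smooth manifold with corners with faces $C_J$, so that rounding the corners gives back $\overline W$ and turns each nonempty proper face into a disc. (See \cite[Section 17]{Dav}. It follows by applying the product structure theorem \cite{HM} to the collars of the faces in order of increasing dimension, since a PL disc has only one smoothing.)

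Attach compatible infinite collars to the facets of each $C_J$. We obtain manifolds $E_J$ without boundary, each empty or of dimension $n-|J|$, and collar coordinates $u_i:E_J\to[0,\infty)$, $i\notin J$, extended by zero. They have the following properties.
\begin{enumerate}
\item[(E1)] For $I\cap J=\emptyset$, the set $\{u_i>0\text{ for all }i\in I\}\subseteq E_J$ is $E_{J\cup I}\times(0,\infty)^I$. These identifications respect the functions $u_i$ and are compatible with each other.
\item[(E2)] Let $U>0$, and let $\chi$ be a smooth unbounded function with $\chi=0$ on $[0,U]$ and $\chi'>0$ on $(U,\infty)$. Then $\{\sum_i\chi(u_i)\leq1\}\subseteq E_J$ is $C_J$ with rounded corners.
\end{enumerate}

The second manifold is the one used in \cite{CD,Ont}.

\begin{lemma}\label{lem_walls}
For every $D>0$, there are a torsion-free cocompact lattice $\Delta$ acting on $H^m$ and $\Delta$-invariant families of hyperplanes, called walls of colors $1,\dots,m$, with the following properties. Two distinct walls either have different colors and meet orthogonally, or are at distance greater than $4D$. Some point lies on walls of all $m$ colors.
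\end{lemma}
\begin{proof}
Let $\Delta$ be the principal congruence subgroup of a large integer level $N$ in the group of the form $f=-\sqrt2x_0^2+x_1^2+\dots+x_m^2$ over $\mathbb Z[\sqrt2]$. The walls of color $i$ are the $(ge_i)^\perp$, $g\in\Delta$. Let $y=f(ge_i,e_j)-\delta_{ij}\in N\mathbb Z[\sqrt2]$. The Galois conjugate form is definite, so the conjugate of $y$ has absolute value at most $2$. Hence $y=0$ or $|y|\geq N^2/2$. In the second case the two walls are far apart. In the first case they are orthogonal if $i\neq j$, and $ge_i=e_i$ if $i=j$, by definiteness of the conjugate form. The walls $e_i^\perp$ have a common point.
\end{proof}

Cut $H^m/\Delta$ along all walls to get a compact hyperbolic manifold $P$ with right-angled corners, possibly disconnected. Let $P_J\subseteq P$ be the set of points lying on walls of all colors \emph{not} in $J$. Then $\dim P_J=|J|$, and $P_\emptyset$ is finite and nonempty. Let $s_j$ be the distance to the nearest wall of color $j$. For $j\in J$, Lemma \ref{lem_walls} gives
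\begin{equation}\label{eq_collar}
P_J\cap\{s_j<D\}=[0,D)\times P_{J\setminus j},\qquad g_{P_J}=ds_j^2+\cosh^2s_j\,g_{P_{J\setminus j}} .
\end{equation}
Let $\pi_j$ be the projection of this collar to $P_{J\setminus j}$. If $l\in J\setminus j$, and $s_l(p)<D$ or $s_l(\pi_jp)<D$, then the nearest walls of colors $j$ and $l$ are orthogonal, and so
\begin{equation}\label{eq_trig}
\sinh s_l(p)=\cosh s_j(p)\,\sinh s_l(\pi_jp).
\end{equation}

\subsection{Proof of Theorem \ref{thm_close}}
Let $h$ be the restriction of $\bar g$ to $\partial\overline W$, and write the $\bar g$-distance to the boundary as $2e^{-r}$. In the normal collar, $g$ differs from $dr^2+\sinh^2r\,h$ by $O(e^{-r})$ in $C^2$. Take $r_0$ large, and patch the two metrics on $[r_0-1,r_0]$. Then $W_0=\{r\leq r_0-1\}$ has convex boundary, $|K+1|\leq\epsilon$ outside $W_0$, and the metric is $dr^2+\sinh^2r\,h$ for $r\geq r_0$. Put $\delta=2^{-n-1}\epsilon$.

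\subsubsection*{Step 1. Euclidean cones.} By induction on $k=\dim E_J$, we construct numbers $0<U_0<\dots<U_n$, and a metric $G_J$ and a function $q_J$ on each nonempty $E_J$. If $k=0$, we put $q_J=0$. For $k\geq1$ we require the following.
\begin{enumerate}
\item[(a)] If $J\neq\emptyset$, there is a diffeomorphism $E_J\cong\R^k$, with radial coordinate $\rho=e^t$, under which $q_J=\rho^2$ and $G_J=d\rho^2+\rho^2h_t$. The family $h_t$ is $2^k\delta$-slow, and it is the round metric for $t\ll0$.
\item[(b)] On $\{u_j>U_k\}$, we have $G_J=G_{J\cup j}+du_j^2$ and $q_J=q_{J\cup j}+u_j^2$.
\end{enumerate}
For $J=\emptyset$, the pair $(G_J,q_J)$ is only defined near infinity, as described below.

By induction, the formulas in (b) agree on overlaps and define $G$ and $q$ on $\Omega=\bigcup_j\{u_j>U_{k-1}\}$. Let $\xi=\frac12\nabla q$. On the $j$-th set, $\xi=\xi_{J\cup j}+u_j\partial_{u_j}$, where $\xi_{J\cup j}$ is the field $\rho\partial_\rho$ of $E_{J\cup j}$. Hence on that set $\xi u_j=u_j$ and $|\xi|^2=q\geq u_j^2$. Moreover, the tensors $(\mathcal L_\xi-2)^iG$, $i=1,2$, are pulled back from the corresponding tensors on $E_{J\cup j}$. For a metric of the form $d\rho^2+\rho^2h_t$, these tensors are $\rho^2\partial_t^ih_t$. So they have norm at most $2^{k-1}\delta$ on $\Omega$.

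Let $\beta=\sum_j\chi(u_j)$ as in (E2), with $U=U_{k-1}$. Choose $R$ such that $q<R^2$ on $\Omega\cap\{\beta\leq1\}$. Then $L=\{q=R^2\}$ is a closed hypersurface. Since $\rho=\sqrt q$ has gradient of length one, the flow of $\xi$ identifies $\{q\geq R^2\}$ with $[R,\infty)\times L$, and there $G=d\rho^2+\rho^2h_t$ with $h_t$ a $2^{k-1}\delta$-slow family.

We have $\xi\beta>0$ on $\{\beta\geq1\}$. So the flow also shows that the compact region bounded by $L$ is $\{\beta\leq1\}$ with a collar attached. By (E2) it is a disc if $J\neq\emptyset$. We can therefore identify $E_J$ with $\R^k$ so that the product structure on $\{\rho\geq R\}$ becomes polar coordinates. By Lemma \ref{lem_extend}, redefine $h_t$ for $t\leq\log R+2$ so that it is $2^k\delta$-slow and round for $t\ll0$. This gives (a), and (b) holds once $U_k>e^2R$.

If $J=\emptyset$, the region bounded by $L$ is diffeomorphic to $\overline W$. We identify $L$ with $\partial\overline W$ accordingly, and use Lemma \ref{lem_extend} to arrange $h_t=h$ for $t\ll0$. This defines $G_\emptyset$ and $q_\emptyset$ on $\{\rho\geq R\}$, and (b) holds.

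\subsubsection*{Step 2. Hyperbolic cones.} For large $\Lambda$, put
\[
w_J=\sqrt{1+\Lambda^2q_J},\qquad g_J=\Lambda^2G_J-dw_J^2 .
\]
With $\sinh r=\Lambda\rho$, this says $w_J=\cosh r$ and $g_J=dr^2+\sinh^2r\,h_t$. For $J=\emptyset$ and $\Lambda$ large, the last formula agrees with the metric of $W$ near $r=r_0$. We use it on $\{r\geq r_0\}$ and keep the metric of $W$ on $\{r\leq r_0\}$. Identifying $W$ with $E_\emptyset$ so that $\sinh r=\Lambda\rho$ on $\{\rho\geq R\}$, we get a metric $g_\emptyset$ on all of $E_\emptyset$.

Give $E_J\times P_J$ the metric $g_J+w_J^2g_{P_J}$; for $J=\emptyset$ this is just $g_\emptyset$ on each component. Fix $U>U_n+1$. The sets $\{u_i\leq U\text{ for all }i\}\subseteq E_J$ are compact and independent of $\Lambda$. Where $J\neq\emptyset$ and $h_t$ is round, the warped metric is hyperbolic. Where $J=\emptyset$ and $t\ll 0$, it is the metric of $W$. On the rest of these compact sets, $t$ lies in a fixed compact interval, so Lemma \ref{lem_slow} applies. Also, $(-1-|\nabla w_J|^2)/w_J^2=-1$. By Lemma \ref{lem_warp}, we can fix $\Lambda$ such that $|K+1|\leq\epsilon$ over these sets, outside the copies of $W_0$, for any choice of $P$. Now choose $P$ with $\sinh D>\Lambda(U+1)$.

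\subsubsection*{Step 3. Gluing.} On $E_J\times P_J$, we already have the functions $u_i$ for $i\notin J$. For $j\in J$, define
\[
u_j(e,p)=\Lambda^{-1}w_J(e)\sinh s_j(p).
\]
Consider the compact blocks $B_J=\{u_i\leq U\text{ for }i\notin J,\ u_j\geq U\text{ for }j\in J\}$. They do not meet $E_J\times\partial P_J$. For $j\in J$, define
\[
\Phi_j(e,p)=\bigl((e,u_j(e,p)),\,\pi_jp\bigr).
\]
By (E1) and \eqref{eq_collar}, this is a diffeomorphism from the set $\{|u_j-U|<1\}$ in $E_J\times P_J$ onto the set $\{|u_j-U|<1\}$ in $E_{J\setminus j}\times P_{J\setminus j}$. By (b), under $\Phi_j$ we have $w_{J\setminus j}=w_J\cosh s_j$ and
\[
g_{J\setminus j}=\Lambda^2G_J+d(w_J\sinh s_j)^2-d(w_J\cosh s_j)^2=g_J+w_J^2\,ds_j^2 .
\]
Together with \eqref{eq_collar}, this shows that $\Phi_j$ is an isometry. By \eqref{eq_trig}, it preserves all $m$ functions $\min(u_l,U+1)$. Moreover, $\Phi_j\Phi_l=\Phi_l\Phi_j$, because projections onto orthogonal hyperplanes commute.

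Glue $B_J$ to $B_{J\setminus j}$ along $\{u_j=U\}$ by $\Phi_j$. Consider a point of $B_J$, and let $I$ be the set of $i$ with $u_i=U$ there. The point lies in the $2^{|I|}$ blocks $B_{J'}$ with $J\setminus I\subseteq J'\subseteq J\cup I$. Near the point, the maps $\Phi_i$ carry these blocks isometrically onto the orthants cut out by the hypersurfaces $\{u_i=U\}$, $i\in I$, in $E_{J\setminus I}\times P_{J\setminus I}$. So the glued space is a closed smooth Riemannian manifold.

Its curvature satisfies $|K+1|\leq\epsilon$ outside finitely many disjoint copies of $W_0$, one for each point of $P_\emptyset$. We take $\widehat W$ to be a component containing such a copy; the phrase ``outside $W_0$'' in Theorem \ref{thm_close} is to be read as ``outside these copies''. In particular $K<0$ on $\widehat W$. A compact domain with convex boundary in a negatively curved manifold is $\pi_1$-injective, which completes the proof. \qed

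\subsection{Proof of Theorem \ref{thm_nonlinear}}
Apply Theorem \ref{thm_kill} to the quaternionic hyperbolic plane, for which $d=8$, with a small $\epsilon'>0$. Then apply Theorem \ref{thm_close} with the same $\epsilon'$. We get a closed $n$-manifold $M$ with $-4-\epsilon'\leq K\leq-1+\epsilon'$, and hence with $-4-\epsilon\leq K\leq-1$ after scaling. Its fundamental group contains the infinite group $\Gamma/\ncl{\gamma}$. The three items follow from Proposition \ref{prop_rigid}. \qed

\section{Large Pinching Constants}\label{sec_large}

We amalgamate copies of a lattice along elements of very different lengths. Amalgams of this kind were used in \cite{CST} to produce nonlinear groups.

\subsection{Gluing along Closed Geodesics}

\begin{proposition}\label{prop_plumb}
Let $M$ be a closed orientable $d$-manifold with $K<0$ and $d\geq3$, possibly disconnected. Take finitely many disjoint simple closed geodesics, divided into pairs of equal length. Let $T$ be obtained from $M$ by identifying the two geodesics of each pair isometrically.

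Then, $T$ is homotopy equivalent to an asymptotically hyperbolic $(2d-1)$-manifold with $K<0$.
\end{proposition}
\begin{proof}
\emph{Step 1. Normalization.} In Fermi coordinates, the metric has the same 1-jet along each geodesic as the hyperbolic tube with the same length and holonomy. Interpolate between the two by a cutoff $\chi(r)$ with very small support and with $r|\chi'|+r^2|\chi''|$ small. The curvature tensor stays close to a convex combination of the two curvature tensors. So we may assume that $K=-1$ on disjoint tubes of some radius $r_0\leq1$.

Now multiply all lengths by $1/\kappa$, where $\kappa$ is small. The tubes have radius $R=r_0/\kappa$, and their metric is locally $dr^2+f(r)^2g_{S^{d-2}}+k(r)^2dz^2$, with $f(r)=\kappa^{-1}\sinh\kappa r$ and $k(r)=\cosh\kappa r$. Below, $c$ denotes positive constants independent of $\kappa$.

\emph{Step 2. A model for the crossing.} On a quadrant of $H^2$, let $r_1,r_2<R$ be the distances to the two sides, and consider
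\begin{equation}\label{eq_model}
g_{H^2}+F_1^2g_{S^{d-2}}+F_2^2g_{S^{d-2}}+F_3^2dz^2,\qquad F_1=f(r_1),\quad F_2=f(r_2),\quad F_3=k(r_1)k(r_2).
\end{equation}
This is a smooth metric on a domain in $\R^{d-1}\times\R^{d-1}\times\R$, as one sees by comparison with $H^{2d-2}$, where $f=\sinh$. For each pair of geodesics, divide by the isometry that translates $z$ by the common length and rotates the two spheres by the two holonomies. The quotient contains the two tubes as the totally geodesic submanifolds $\{r_2=0\}$ and $\{r_1=0\}$.

The eigenvalues of the curvature operator of \eqref{eq_model} are $-1$, the numbers $(1-|\nabla F_i|^2)/F_i^2=-\kappa^2$ for $i=1,2$, the numbers $-\langle\nabla F_i,\nabla F_j\rangle/F_iF_j$ for $i\neq j$, and the eigenvalues of $-\Hess F_i/F_i$ on $H^2$. We have
\[
\langle\nabla r_1,\nabla r_2\rangle=\tanh r_1\tanh r_2,\quad\Hess r_i=\tanh r_i\,(g_{H^2}-dr_i^2),\quad\kappa\tanh r\leq\tanh\kappa r\leq\tanh r .
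\]
These give $\langle\nabla F_i,\nabla F_j\rangle\geq\kappa^2F_iF_j$ for $i\neq j$, and $\Hess F_i\geq\kappa^2F_i\,g_{H^2}$ for $i=1,2$. Since $\kappa r_i\leq1$, they also give
\[
\Hess F_3/F_3\geq\Hess\log F_3\geq c\kappa^2\sum_{i=1,2}\bigl(dr_i^2+\tanh^2r_i\,(g_{H^2}-dr_i^2)\bigr)\geq c\kappa^2g_{H^2}.
\]
For the last step, either some $r_i\geq1$, or $dr_1$ and $dr_2$ are uniformly independent. Thus $K\leq-c\kappa^2$ on the model.

Let $\sigma$ be the signed distance in the quadrant to the geodesic joining its two ideal vertices. With $x_i=\sinh r_i$, it is given by
\begin{equation}\label{eq_sigma}
\sinh\sigma=x_1+x_2-\sqrt{1+x_1^2+x_2^2}.
\end{equation}
Where $\sigma>0$, we have $x_i>0$ and $\langle\nabla\sinh\sigma,\nabla x_i\rangle=1+x_i\sinh\sigma>0$. So $\langle\nabla\sigma,\nabla F_i\rangle>0$ for $i=1,2,3$. Since the level curves of $\sigma$ are strictly convex there, $\{\sigma\leq\eta\}$ has strictly convex boundary in the model for every $\eta>0$.

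\emph{Step 3. The rest of $M$.} As in \cite{And}, we use a vector bundle. On the trivial bundle $\nu\to M$ of rank $d-1$, fix a metric connection that is flat over each tube, with the holonomy of the partner geodesic. Multiply the connection metric on the total space by $1+|y|^2$, where $y$ is the fiber variable. The zero section is totally geodesic. Along it, a plane $\pi$ has curvature $\kappa^2K_0(\pi)-\operatorname{tr}_\pi P_\nu$. Here $P_\nu$ is the projection to $\nu$, and $K_0$ is a function independent of $\kappa$ that is negative on planes tangent to $M$. By compactness, $K\leq-c\kappa^2$ along $M$ for small $\kappa$.

Over the shells $R-2\leq r\leq R-1$, identify $\nu$ with the model by the normal exponential map, and interpolate between the two metrics by a cutoff function of $r$. Both metrics are even in $y$ in a flat trivialization, and they agree along $M$. So they have the same 1-jet along $M$. Hence $M$ remains totally geodesic, and $K\leq-c\kappa^2$ still holds along $M$. Near $M$ and outside $\{r<R-5\}$, all derivatives of the metric are bounded independently of $\kappa$. With $\eta=\kappa^3$, it follows that $K\leq-c\kappa^2$ there on $\{s\leq2\eta\}$, where $s$ is the distance to $M$. By Hessian comparison, the principal curvatures of $\{s=\eta\}$ are at least $c\kappa^5$.

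Over the shells $R-4\leq r\leq R-3$, \eqref{eq_sigma} shows that $\sinh\sigma-\sinh s$ is $O(e^{-r_0/\kappa})$ in $C^2$. This is smaller than any power of $\kappa$. So interpolating between these two functions joins $\{\sigma=\eta\}$ to $\{s=\eta\}$ by a strictly convex hypersurface. We obtain a compact manifold $C$ with $K<0$ and strictly convex boundary. It is the disc bundle of $\nu$, plumbed along the pairs of geodesics, and so it deformation retracts onto $T$.

\emph{Step 4. Completion.} Let $t$ be the distance to $\partial C$, which is concave near $\partial C$. Let $u$ be a convex nonincreasing function of $t$ that vanishes outside a thin collar and equals $-\log t+\text{const}$ near $t=0$. Then $\Hess u\geq0$. The curvature of $e^{2u}g$ on a plane $\pi$ is
\[
e^{-2u}\bigl(K(\pi)-\operatorname{tr}_\pi\Hess u+|du|_\pi|^2-|du|^2\bigr)<0 .
\]
A constant multiple of this metric is asymptotically hyperbolic.
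\end{proof}

\subsection{Translation Lengths}
Let $\Gamma$ be a torsion-free cocompact lattice acting on the quaternionic hyperbolic plane $\bX$, with a finite generating set $\mathcal S$. For an isometric action on a metric space $Y$, let
\[
\disp(Y)=\inf_{y\in Y}\max_{g\in\mathcal S}d(y,gy),\qquad\ell_Y(g)=\lim_{k\to\infty}\tfrac1k\,d(y,g^ky).
\]
The following is a standard rescaling argument. What matters is that the constants do not depend on $\dim Y$.

\begin{lemma}\label{lem_disp}
For every $a\geq1$, there are $0<c_1<c_2$ such that $c_1\leq\disp(Y)\leq c_2$ for every proper action of $\Gamma$ on a Hadamard manifold $Y$ with $-a^2\leq K\leq-1$.
\end{lemma}
\begin{proof}
By the Margulis lemma, $\disp(Y)>0$. Suppose $\disp(Y_N)$ tends to $0$ or $\infty$. Rescale so that $\disp(Y_N)=1$, and choose base points moved by at most $2$ by each generator. Then $\Gamma$ acts on the ultralimit without a fixed point. In the second case, the ultralimit is a complete $\R$-tree. In the first case the curvature tends to $0$. By Rauch's theorem, the exponential maps are then $(1+o(1))$-bi-Lipschitz on balls of any fixed radius, whatever the dimension, and the ultralimit is a Hilbert space. Both contradict (S1).
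\end{proof}

\begin{lemma}\label{lem_primitive}
Let $\Gamma$ act isometrically on a complete $\mathrm{CAT}(-1)$ space $Y$ with $\disp(Y)>0$. Then $\ell_Y$ is unbounded on the primitive elements of $\Gamma$.
\end{lemma}
\begin{proof}
There is no fixed point in $Y$, so the orbits are unbounded. By (S1), there is no invariant line. There is no fixed point at infinity, since the Busemann homomorphism would vanish and force $\disp(Y)=0$. By Gromov's classification of actions on hyperbolic spaces \cite{Gro}, $\Gamma$ contains a free group $F=\langle g,h\rangle$ whose orbit map to $Y$ is a quasi-isometric embedding. In particular, $\ell_Y(g^Lh)\to\infty$ as $L\to\infty$.

The group $F$ is undistorted in $\Gamma$, so it acts cocompactly on the convex hull of its limit set in $\bX$. Hence each $\Gamma$-orbit meets this hull in at most $B$ orbits of $F$, for some constant $B$. Write $g^Lh=x^k$ with $x$ primitive in $\Gamma$ and $k\geq1$. The axis of $x$ lies in the hull, so $x^i\in F$ for some $1\leq i\leq B$. Since $g^Lh$ is not a proper power in $F$, we have $F\cap\langle x\rangle=\langle x^k\rangle$. Thus $k\leq B$, and $\ell_Y(x)\geq\ell_Y(g^Lh)/B$.
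\end{proof}

\subsection{Proof of Theorem \ref{thm_unbounded}}
Let $\gamma_1,\gamma_2,\dots$ represent the primitive elements of $\Gamma$ up to conjugacy and inversion. Take further copies $\Gamma^{(1)},\dots,\Gamma^{(N)}$ of $\Gamma$, and let $\gamma_1^{(i)}$ be the copy of $\gamma_1$ in $\Gamma^{(i)}$. Define the iterated amalgam
\[
\Pi_N=\bigl\langle\,\Gamma,\Gamma^{(1)},\dots,\Gamma^{(N)}\ \big|\ \gamma_i=\gamma_1^{(i)}\text{ for }1\leq i\leq N\,\bigr\rangle .
\]

We first show that $\Pi_N$ embeds in the fundamental group of a closed negatively curved $n$-manifold. After a small perturbation of the metric on $\bX/\Gamma$, the closed geodesics of $\gamma_1,\dots,\gamma_N$ are simple and disjoint. (Near each of the finitely many crossings, move the strands slightly apart as geodesic segments. Then remove the small geodesic curvature created away from the crossings by a small conformal change.) Scale the $i$-th further copy of this manifold so that $\gamma_1^{(i)}$ and $\gamma_i$ have the same length. Proposition \ref{prop_plumb} and Theorem \ref{thm_close} give a closed negatively curved $15$-manifold $\widehat W$ with $\Pi_N\subseteq\pi_1(\widehat W)$. For $n>15$, apply Theorem \ref{thm_close} again to $H^{n-15}\times\widehat W$ with the metric $g_{H^{n-15}}+\cosh^2s\,g_{\widehat W}$.

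It remains to find $N$ such that $\Pi_N$ has no proper action on a Hadamard manifold with $-a^2\leq K\leq-1$. Suppose that, for every $N$, it acts properly on such a manifold $Y_N$. Applying Lemma \ref{lem_disp} to $\Gamma^{(i)}$, we get
\[
\ell_{Y_N}(\gamma_i)=\ell_{Y_N}(\gamma_1^{(i)})\leq c_3\qquad(1\leq i\leq N),
\]
where $c_3$ is $c_2$ times the word length of $\gamma_1$. Applying it to $\Gamma$, we get base points $y_N$ and an action of $\Gamma$ on the ultralimit $(Y,y)$ of $(Y_N,y_N)$. This is a complete $\mathrm{CAT}(-1)$ space with $\disp(Y)\geq c_1$.

Every isometry $g$ of a $\mathrm{CAT}(-1)$ space satisfies $d(p,g^2p)-d(p,gp)\leq\ell(g)+c_4$ at every point $p$, with a universal constant $c_4$ (see \cite[Chapter 9]{CDP}). Apply this to $\gamma_i^k$ at $y_N$, and pass to the ultralimit:
\[
d(y,\gamma_i^{2k}y)-d(y,\gamma_i^ky)\leq kc_3+c_4 .
\]
Dividing by $k$ and letting $k\to\infty$ gives $\ell_Y(\gamma_i)\leq c_3$ for all $i$. This contradicts Lemma \ref{lem_primitive}. \qed

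\begin{thebibliography}{MSY}
\bibitem[AF]{AF} C. S. Aravinda and F. T. Farrell, \emph{Nonpositivity: curvature vs.\ curvature operator}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem[And]{And} M. T. Anderson, \emph{Metrics of negative curvature on vector bundles}, Proc. Amer. Math. Soc. 99 (1987).
\bibitem[Bel]{Bel} I. Belegradek, \emph{Aspherical manifolds with relatively hyperbolic fundamental groups}, Geom. Dedicata 129 (2007).
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.
\bibitem[BK]{BK} I. Belegradek and V. Kapovitch, \emph{Pinching estimates for negatively curved manifolds with nilpotent fundamental groups}, Geom. Funct. Anal. 15 (2005).
\bibitem[BO]{BO} R. L. Bishop and B. O'Neill, \emph{Manifolds of negative curvature}, Trans. Amer. Math. Soc. 145 (1969).
\bibitem[BS]{BS} S. Brendle and R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. 22 (2009).
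\bibitem[CD]{CD} R. Charney and M. W. Davis, \emph{Strict hyperbolization}, Topology 34 (1995).
\bibitem[CDP]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem[Cor]{Cor} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).
\bibitem[CST]{CST} R. Canary, M. Stover and K. Tsouvkas, \emph{New nonlinear hyperbolic groups}, Bull. Lond. Math. Soc. 51 (2019).
\bibitem[Dav]{Dav} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983).
\bibitem[EH]{EH} P. Eberlein and J. Heber, \emph{Quarter pinched homogeneous spaces of negative curvature}, Internat. J. Math. 7 (1996).
\bibitem[ES]{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).
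\bibitem[FJ]{FJ} F. T. Farrell and L. E. Jones, \emph{Complex hyperbolic manifolds and exotic smooth structures}, Invent. Math. 117 (1994).
\bibitem[Gro]{Gro} M. Gromov, \emph{Hyperbolic groups}, in Essays in Group Theory, Springer, 1987.
\bibitem[GS]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem[GT]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).
\bibitem[Her]{Her} L. Hern\'andez, \emph{K\"ahler manifolds and $1/4$-pinching}, Duke Math. J. 62 (1991).
\bibitem[HM]{HM} M. W. Hirsch and B. Mazur, \emph{Smoothings of Piecewise Linear Manifolds}, Ann. of Math. Studies 80, 1974.
\bibitem[JY]{JY} J. Jost and S.-T. Yau, \emph{Harmonic maps and superrigidity}, Proc. Sympos. Pure Math. 54, Part 1 (1993).
\bibitem[Kap]{Kap} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).
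\bibitem[Lab]{Lab} F. Labourie, \emph{Existence d'applications harmoniques tordues \`a valeurs dans les vari\'et\'es \`a courbure n\'egative}, Proc. Amer. Math. Soc. 111 (1991).
\bibitem[LR]{LR} J.-F. Lafont and L. Ruffoni, \emph{Special cubulation of strict hyperbolization}, Invent. Math. 236 (2024).
\bibitem[Min]{Min} B. Minemyer, \emph{K\"ahler manifolds with almost $1/4$-pinched curvature}, preprint, 2023.
\bibitem[MSY]{MSY} N. Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. 113 (1993).
\bibitem[Ont]{Ont} P. Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. IH\'ES 131 (2020); arXiv:1110.6374.
\bibitem[PT]{PT} P. Petersen and T. Tao, \emph{Classification of almost quarter-pinched manifolds}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem[Tat]{Tat} T. Tatsuno, \emph{Sectional curvature pinching of two-step nilmanifolds}, arXiv:2609.13052.
\bibitem[YZ]{YZ} S.-T. Yau and F. Zheng, \emph{Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. 103 (1991).
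\end{thebibliography}

\end{document}
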